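\documentclass[a4paper, leqno, twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\Fcal}{\mathcal{F}}
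\newcommand{\bL}{\boldsymbol{\Lambda}}
\newcommand{\bg}{\boldsymbol{\gamma}}

\newtheorem{theorem}{Theorem}\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Shifted Heegner points]{Shifted Heegner points and the mixing conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Michel and Venkatesh conjectured that a Heegner point and its translate by an ideal class become independent on the modular surface when the least norm of an ideal in that class tends to infinity. Khayutin proved this for discriminants~$D$ at which two fixed primes split, assuming that there are no Landau--Siegel zeros. We remove the assumption on zeros, and we allow one of the two primes to grow like~$|D|^{o(1)}$. The proof combines the discrepancy trick with the structure of approximate subgroups of~$\SL_2(\Z_p)\times\SL_2(\Z_p)$.
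\end{abstract}
\maketitle
\allowdisplaybreaks\frenchspacing

\section{Introduction}
A measure that is invariant under an effectively mixing transformation can be shown to equidistribute even if it is dominated by an equidistributed measure only up to an unbounded factor. This principle, the \emph{discrepancy trick}, was used by Aka and Einsiedler~\cite{AE} for subcollections of closed geodesics, and by Luethi~\cite{Lu} to single out the primitive rational points on horospheres in Hilbert modular surfaces. We apply it to a problem in which an unbounded factor has been the obstacle. We describe that problem first.

\subsection{Motivation}
Let~$Y=\SL_2(\Z)\backslash\mathbb{H}$ be the space of lattices in~$\C$ up to homothety, with its hyperbolic probability measure~$m_Y$. Let~$D<0$ be a fundamental discriminant and~$\Cl(D)$ the class group of~$\Q(\sqrt D)\subset\C$. A fractional ideal~$\fa$ is a lattice, and so it defines a Heegner point~$z(\fa)\in Y$ depending only on its class. These points equidistribute as~$D\to-\infty$. Linnik~\cite{Linnik} showed this when a fixed prime splits, and Duke~\cite{Duke} showed it in general.

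Now fix~$\fs\in\Cl(D)$ and consider the pairs
\begin{equation}\label{eq:pairs}
  \big(z(\fa),z(\fs\fa)\big)\in Y\times Y\qquad(\fa\in\Cl(D)).
\end{equation}
They lie on the Hecke correspondence of degree~$\fN(\fs)$, where~$\fN(\fs)$ is the least norm of an integral ideal in~$\fs$. The \emph{mixing conjecture} of Michel and Venkatesh~\cite{MV} asserts that this is the only obstruction: the pairs~\eqref{eq:pairs} should equidistribute whenever~$\fN(\fs)\to\infty$.

In the parallel setting of integer points on spheres, Ellenberg, Michel and Venkatesh~\cite{EMV} treated shifts with~$\fN(\fs)\le|D|^{1/2-\varepsilon}$ by Linnik's method. For general shifts, Khayutin~\cite{Kh} proved the conjecture under two assumptions. First, two fixed primes must split. Then the joinings theorem of Einsiedler and Lindenstrauss~\cite{EL} applies, and it remains to show that no mass accumulates on a fixed Hecke correspondence. This requires an upper bound for a shifted convolution sum that is sharp up to a \emph{bounded} factor. A sieve provides the bound under the second assumption, that the fields have no Landau--Siegel zero.

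Blomer, Brumley and Khayutin~\cite{BBK} proved the conjecture on compact quotients without splitting conditions, assuming the generalized Riemann hypothesis and, for Shimura curves, the Ramanujan conjecture. The companion problem for two different quaternion algebras was solved under the generalized Riemann hypothesis in~\cite{BB}, and for fields with many small split primes in~\cite{BBR}. For the related problem of representing binary forms by quaternary forms, Kim, Wieser and Yang~\cite{KWY} use measure rigidity to obtain the existence of representations. To our knowledge, every earlier proof of equidistribution of~\eqref{eq:pairs} for general shifts makes an assumption on the zeros of~$L$-functions.

\subsection{Setup}
We will prove the following.
\begin{theorem}\label{thm:main}
  Fix a prime~$p$. For each~$i\in\mathbb{N}$ let~$D_i<0$ be a fundamental discriminant, let~$\fs_i\in\Cl(D_i)$, and let~$\ell_i\ne p$ be a prime. Assume that~$p$ and~$\ell_i$ split in~$\Q(\sqrt{D_i})$, and that
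  \begin{equation*}
    \fN(\fs_i)\to\infty,\qquad\log\ell_i=o(\log|D_i|).
  \end{equation*}
  Then, with~$S_i=\Cl(D_i)$, we have for all~$f\in C_c(Y\times Y)$
  \begin{equation*}
    \frac1{|S_i|}\sum_{\fa\in S_i}f\big(z(\fa),z(\fs_i\fa)\big)\longrightarrow\int_{Y\times Y}f\,\mathrm{d}(m_Y\otimes m_Y).
  \end{equation*}
  The same holds for any subsets~$S_i\subseteq\Cl(D_i)$ of cardinality~$|D_i|^{1/2-o(1)}$ that are invariant under multiplication by the prime ideals above~$p$ and~$\ell_i$.
\end{theorem}
The first assertion is a special case of the second, by Siegel's lower bound for the class number.
\begin{remark}
  For constant~$\ell_i$ this is Khayutin's theorem for pairs of Heegner points of fundamental discriminant, without the assumption on zeros. In general only one congruence condition is imposed, as in Linnik's theorem. The condition on~$\ell_i$ is mild: for fixed~$\delta>0$, the large sieve shows that all but~$(\log X)^{O_\delta(1)}$ fundamental discriminants with~$|D|\le X$ have a split prime~$\ell\neq p$ below~$|D|^\delta$. We obtain no rate of convergence, and we do not prove the conjecture in the absence of splitting conditions.
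\end{remark}
Here is an outline of the proof for large shifts. Let~$\fp$ and~$\fl$ be primes above~$p$ and~$\ell$. In reduced bases, the sublattices~$\fp^k\fa\subset\fa$ and~$\fp^k\fs\fa\subset\fs\fa$ define a random point~$\Xi_k$ of~$\mathbf{P}^1(\Z/p^k\Z)^2$. By the discrepancy trick it suffices to show that the entropy of~$\Xi_k$ is maximal up to~$o(k)$. We may take~$k$ almost as large as~$\log|D|$, and then losses of size~$|D|^{o(1)}$ are harmless. Hence the divisor bound can replace the sieve. The joinings theorem gives no information at such scales, so it has to be replaced as well.

Multiplication by~$\fl^N$ preserves the law of~$\Xi_k$ and moves~$\Xi_k$ by a random element of~$\SL_2(\Z[1/\ell])^2$. For a suitable~$k$, this element is nearly independent of~$\Xi_k$. If the entropy of~$\Xi_k$ is not nearly maximal, the element must therefore concentrate on a coset of a small approximate subgroup modulo~$p^k$. Both projections of this subgroup are large, and a version of Goursat's lemma forces the two coordinates of the element to be linked by a rational matrix of small height. Then many of the pairs~\eqref{eq:pairs} are~$\ell$-adically very close to one Hecke correspondence, which the divisor bound excludes.

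The independence step is a finitary relative of the product structure of leafwise measures~\cite{EK}, and the choice of~$k$ resembles Tao's entropy decrement~\cite{TaoChowla}. The passage to approximate subgroups follows Bourgain and Gamburd~\cite{BG}; see~\cite{TZ} for expansion in~$\SL_2\times\SL_2$ with fixed generators. The count near a Hecke correspondence uses the parametrization found in~\cite{GZ,Kh}. For small shifts our argument is a variant of Linnik's method as used in~\cite{EMV}.

\subsection{Organization of the paper}
Section~\ref{sec:discrepancy} gives a form of the discrepancy trick with an exponential bound. Section~\ref{sec:general} contains general results on entropy and approximate subgroups. Section~\ref{sec:classgroup} contains all the counting in the class group. In Section~\ref{sec:entropy} we show that~$\Xi_k$ has nearly maximal entropy, and in Section~\ref{sec:final} we deduce Theorem~\ref{thm:main}.

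\section{Effective mixing and large deviations}\label{sec:discrepancy}
All implied constants may depend on~$p$. A sublattice is called \emph{cyclic} if the quotient is cyclic. Let~$Y_0(q)$ be the space of homothety classes of pairs~$\Lambda'\subseteq\Lambda$ of lattices in~$\C$ with~$\Lambda'$ cyclic of index~$q$, with its hyperbolic probability measure. The maps~$\pi_1,\pi_2:Y_0(q)\to Y$ that retain~$\Lambda$ and~$\Lambda'$ respectively preserve measure. Put
\begin{equation*}
  X_q=\SL_2(\Z)\backslash\big(\SL_2(\R)\times\SL_2(\Z/q\Z)\big)\cong\Gamma(q)\backslash\SL_2(\R).
\end{equation*}
On~$Y$, let~$T_m$ be the average over the cyclic sublattices of index~$m$. If~$m$ is a square coprime to~$q$, then~$T_m$ also acts on functions on~$X_q$. Namely,~$T_mF(x)$ is the average of~$F(m^{-1/2}\gamma x)$ over the primitive integer matrices~$\gamma$ of determinant~$m$, taken modulo~$\SL_2(\Z)$ on the left.

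Suppose that~$p\nmid q$. Choose a random point~$\Lambda'\subseteq\Lambda_0$ of~$Y_0(q)$, and a uniformly random chain~$\Lambda_0\supset\Lambda_1\supset\cdots$ with~$\Lambda_t$ cyclic of index~$p^t$ in~$\Lambda_0$. We call
\begin{equation*}
  z_t=(\Lambda'\cap\Lambda_t\subseteq\Lambda_t)\in Y_0(q)
\end{equation*}
the \emph{walk} on~$Y_0(q)$. Its steps~$w_t=(\Lambda'\cap\Lambda_t\subseteq\Lambda_{t-1})$,~$t\ge1$, form a stationary Markov chain on~$Y_0(pq)$, and~$w_t$ determines~$z_t$. Let~$U$ be the transition operator of this chain. On functions of mean zero we have, uniformly in~$q$,
\begin{equation}\label{eq:hecke}
  \|T_m\|_{L^2_0(Y)}\ll m^{-1/5},\qquad\|T_m\|_{L^2_0(X_q)}\ll m^{-1/5},\qquad\|U^L\|_{L^2_0(Y_0(pq))}\ll p^{-L/5}.
\end{equation}
These are the standard bounds for matrix coefficients that follow from the Gelbart--Jacquet estimate towards the Ramanujan conjecture (cf.~\cite{COU}). The last one concerns vectors fixed by an Iwahori subgroup at~$p$.

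In~\cite{AE,Lu} an ergodic average is estimated through its second moment. We have to absorb a larger loss, so we need an exponential bound. Let~$\Fcal_t$ be the~$\sigma$-algebra generated by the choices up to time~$t$, together with any auxiliary randomness that is independent of the walk.

\begin{proposition}\label{prop:discrepancy}
  For every~$\eta\in(0,1)$ there is~$\vartheta>0$ with the following property. Let~$L\ge1$, and let~$u\in L^2(Y_0(pq))$ satisfy~$\|u\|_2\le\vartheta$. For~$t$ in a set of integers~$I\subseteq(L,k]$, let~$\Phi_t$ be an~$\Fcal_t$-measurable random variable with values in~$[-1,1]$ such that
  \begin{equation*}
    |\E(\Phi_t\mid\Fcal_{t-L})|\le u(w_{t-L}).
  \end{equation*}
  Then~$\Prob\big(|\sum_{t\in I}\Phi_t|>4\eta k\big)\ll e^{-ck}$, where~$c>0$ and the implied constant depend only on~$p$,~$\eta$ and~$L$.
\end{proposition}
\begin{proof}
  Along each residue class modulo~$L$, the variables~$\Phi_t-\E(\Phi_t\mid\Fcal_{t-L})$ are bounded martingale differences. By Azuma's inequality, their total sum has absolute value at most~$\eta k$ outside an event of exponentially small probability.

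  The set~$W=\{u>\eta\}$ has measure at most~$v=\vartheta^2/\eta^2$. It remains to show that the chain is exponentially unlikely to visit~$W$ more than~$2\eta k$ times up to time~$k$. Choose~$\vartheta$ so that~$(2v)^{2\eta}\le1/4$. By~\eqref{eq:hecke} there is~$L_0$ such that~$\|1_WU^j1_W\|\le2v$ for all~$j\ge L_0$. So the chain lies in~$W$ at~$s$ prescribed times in one class modulo~$L_0$ with probability at most~$(2v)^{s-1}$. If there are more than~$2\eta k$ visits, then some class contains more than~$2\eta k/L_0$ of them. This has probability at most
  \begin{equation*}
    L_0\,2^{k/L_0+1}(2v)^{2\eta k/L_0-1}\ll_\eta2^{-k/L_0}.\qedhere
  \end{equation*}
\end{proof}

\section{Notation and general results}\label{sec:general}
From now on all objects belong to sequences, whose index we suppress. There will be an integer parameter~$k\to\infty$, and statements are meant for all sufficiently large indices.

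\subsection{Entropy}
We write~$\Ent$ for Shannon entropy and~$\Inf$ for mutual information.
\begin{lemma}\label{lem:entropy}
  Let~$X$ and~$Z$ be random variables taking finitely many values.
  \begin{enumerate}
  \item Suppose that~$X$ takes values in~$\Omega$ and~$\Ent(X)\ge\log|\Omega|-o(k)$. If~$B\subseteq\Omega$ satisfies~$|B|\le e^{-ck}|\Omega|$ with~$c>0$ fixed, then~$\Prob(X\in B)=o(1)$.
  \item Suppose that~$\Inf(X;Z)=o(k)$. Then with probability~$1-o(1)$ the value~$(x,z)$ of~$(X,Z)$ satisfies~$\Prob(x,z)\le e^{o(k)}\Prob(x)\Prob(z)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The first claim follows from~$\Ent(X)\le\log2+\log|\Omega|-ck\,\Prob(X\in B)$. For the second, the variable~$\log\frac{\Prob(x,z)}{\Prob(x)\Prob(z)}$ has mean~$\Inf(X;Z)$. Its negative part has mean at most~$\E\frac{\Prob(x)\Prob(z)}{\Prob(x,z)}\le1$. Apply Markov's inequality to its positive part.
\end{proof}

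\subsection{Approximate subgroups}
Compact groups carry their Haar probability measure. The norm~$\|\sigma\|_2$ of a measure on a finite group is that of its density. We write~$\sigma_1*\sigma_2$ for the law of~$g_1g_2$ with independent~$g_j\sim\sigma_j$, and~$\check\sigma$ for the law of~$g^{-1}$ with~$g\sim\sigma$. A \emph{$K$-approximate subgroup} is a symmetric set~$H\ni1$ such that~$H^2=HH$ is covered by~$K$ left translates of~$H$. It satisfies~$|H^j|\le K^{j-1}|H|$. We use the weighted Balog--Szemer\'edi--Gowers theorem in the following form.
\begin{theorem}[{\cite[\S1.4]{Tao}}]\label{thm:bsg}
  Let~$\sigma$ be a symmetric probability measure on a finite group, let~$K\ge2$, and assume that~$\|\sigma*\sigma\|_2\ge K^{-1}\|\sigma\|_2$. Then there are a~$K^{O(1)}$-approximate subgroup~$H$ of Haar measure at most~$K^{O(1)}\|\sigma\|_2^{-2}$ and an element~$x$ such that~$\sigma(xH)\ge K^{-O(1)}$.
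\end{theorem}

Let~$G=\SL_2(\Z_p)$ and~$\fg=\mathfrak{sl}_2(\Z_p)$, and let~$G(p^a)$ be the principal congruence subgroup of level~$p^a$. For~$a\ge2$ the exponential map shows that~$G(p^{a+t})$ is the set of~$p^t$-th powers of elements of~$G(p^a)$.

\begin{lemma}\label{lem:generation}\leavevmode
  \begin{enumerate}
  \item If~$A\subseteq G$ is open, symmetric and of measure~$\alpha>0$, then~$A^4\supseteq G(p^a)$ for some~$a\ll1+\log(1/\alpha)$.
  \item Let~$a\ge2$, and let~$g\in G$ satisfy~$\Ad(g)\not\equiv1\bmod p^s$. For some~$b\ll a+s$, every element of~$G(p^b)$ is a product of six conjugates of~$g^{\pm1}$ by elements of~$G(p^a)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) This is the quasirandomness argument of~\cite{Gowers}. An irreducible representation~$\pi$ that is non-trivial on~$G(p^a)$ has dimension~$d_\pi\gg p^a$ (cf.~\cite[Lem.~7.1]{BG}). Indeed, its restriction to the upper unipotent group contains a character of conductor~$\gg p^a$, together with all conjugates of that character under the diagonal group. Now
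  \begin{equation*}
    1_A^{*4}(h)=\sum_\pi d_\pi\operatorname{tr}\big(\pi(1_A)^4\pi(h)^{-1}\big),\qquad\sum_\pi d_\pi\|\pi(1_A)\|_{\mathrm{HS}}^2=\alpha,
  \end{equation*}
  and each~$\pi(1_A)$ is self-adjoint. For~$h\in G(p^a)$, the representations trivial on~$G(p^a)$ contribute at least~$\alpha^4$, and the others contribute~$O(\alpha^2p^{-a})$. So the sum is positive once~$p^a$ is a large multiple of~$\alpha^{-2}$.

  (2) Choose~$X\in\fg$ with~$Z=X-\Ad(g)X\not\equiv0\bmod p^s$. For~$t\in\Z_p$ put
  \begin{equation*}
    y(t)=\exp(tp^aX)\,g\exp(-tp^aX)\,g^{-1}\in G(p^a),
  \end{equation*}
  so that~$y(0)=1$ and~$y'(0)=p^aZ$. Let~$E_\pm$ be the two standard nilpotent elements of~$\fg$. The~$\Z_p$-span of~$\Ad(G(p^a))Z$ is stable under
  \begin{equation*}
    \Ad(1+p^aE_\pm)-\Ad(1-p^aE_\pm)=2p^a\operatorname{ad}E_\pm.
  \end{equation*}
  Applying at most five of these operators to~$Z$, we see that the span contains~$p^{O(a+s)}\fg$. It is generated by three vectors~$\Ad(h_j)Z$ with~$h_j\in G(p^a)$. Use three matrix entries as coordinates on~$G(p^a)$. The map~$(t_1,t_2,t_3)\mapsto\prod_jh_jy(t_j)h_j^{-1}$ is then given by convergent power series over~$\Z_p$, and its Jacobian at~$0$ has valuation~$O(a+s)$. Hensel's lemma gives the claim.
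\end{proof}

Let~$V=\operatorname{Hom}(\mathfrak{sl}_2,\operatorname{End}\mathfrak{sl}_2)$, with the action of~$\SL_2\times\SL_2$ given by
\begin{equation*}
  \big((\gamma,\gamma')\Theta\big)(X)=\Ad(\gamma')\,\Theta\big(\Ad(\gamma)^{-1}X\big)\Ad(\gamma')^{-1}.
\end{equation*}
This representation has dimension~$27$ and is defined over~$\Z$. It factors through~$\PGL_2\times\PGL_2$, and over~$\C$ it has no non-zero invariant vector. The next proposition is our substitute for the classification of joinings.

\begin{proposition}\label{prop:goursat}
  There is~$c>0$, depending only on~$p$, with the following property. Fix~$\varepsilon\in(0,1)$ and~$j_0\ge1$. Let~$\kappa$ be a probability measure on~$\SL_2(\Z/p^k\Z)^2$, and put~$\sigma=\check\kappa*\kappa$. Assume that
  \begin{enumerate}
  \item[(a)] $\|\kappa*f\|_2\ge e^{-o(k)}\|f\|_2$ for some function~$f\ne0$ whose support has measure at most~$p^{-\varepsilon k}$;
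  \item[(b)] both marginals of~$\sigma^{*j_0}$ have norm at most~$e^{o(k)}$.
  \end{enumerate}
  Then there are a set~$\Sigma$ with~$\kappa(\Sigma)\ge e^{-o(k)}$ and a vector~$\Theta\in V(\Z)$, not divisible by~$p$, which is fixed modulo~$p^{\lfloor c\varepsilon k\rfloor}$ by all elements of~$\Sigma^{-1}\Sigma$.
\end{proposition}
\begin{proof}
  We first find an approximate subgroup. Normalize~$\|f\|_2=1$. Convolution by~$\sigma$ is positive semidefinite, so the inequalities of Jensen and Young give
  \begin{equation*}
    \|\kappa*f\|_2^{2j}\le\langle\sigma^{*j}*f,f\rangle\le\|\sigma^{*j}\|_2\|f\|_1\le p^{-\varepsilon k/2}\|\sigma^{*j}\|_2.
  \end{equation*}
  Let~$J\to\infty$ so slowly that the left side is at least~$e^{-o(k)}$ for all~$j\le4^J$. All the norms~$\|\sigma^{*j}\|_2$ lie in~$[1,p^{3k}]$. Hence~$\|\sigma^{*2j}\|_2\ge p^{-3k/J}\|\sigma^{*j}\|_2$ for some power of two~$j\in[2^J,4^J]$. Theorem~\ref{thm:bsg} gives an~$e^{o(k)}$-approximate subgroup~$H$ of measure at most~$e^{o(k)}p^{-\varepsilon k}$ and an element~$x$ with~$\sigma^{*j}(xH)\ge e^{-o(k)}$.

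  The last factor of~$\sigma^{*j}$ is~$\kappa$, so some left translate~$\Sigma$ of~$H$ has~$\kappa(\Sigma)\ge e^{-o(k)}$. Note that~$\Sigma^{-1}\Sigma=H^2$. Since~$j\ge j_0$, assumption~(b) and the Cauchy--Schwarz inequality show that both projections of~$H$ have measure at least~$e^{-o(k)}$. Replace~$H$ by its preimage in~$G\times G$. By Lemma~\ref{lem:generation}(1), both projections of~$H^4$ contain~$G(p^a)$ for some~$a$ with~$2\le a=o(k)$.

  Next we show that~$H$ is close to a graph. Let~$s=\lfloor c_0\varepsilon k\rfloor$ for a small constant~$c_0>0$. We claim that
  \begin{equation}\label{eq:kernel}
    (1,g)\in H^{12}\quad\Longrightarrow\quad\Ad(g)\equiv1\bmod p^s.
  \end{equation}
  Indeed, for such~$g$ and all~$h\in G(p^a)$ we have~$(1,hg^{\pm1}h^{-1})\in H^{20}$. If~\eqref{eq:kernel} failed, Lemma~\ref{lem:generation}(2) would give~$\{1\}\times G(p^{O(a+s)})\subseteq H^{120}$. Then~$H^{121}$ would have measure at least~$e^{-o(k)}p^{-O(s)}$. But its measure is at most~$e^{o(k)}p^{-\varepsilon k}$, which is a contradiction if~$c_0$ is small.

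  For~$g\in G(p^a)$ choose~$(g,g')\in H^4$ and put~$\theta(g)=\Ad(g')\bmod p^s$. By~\eqref{eq:kernel}, the map~$\theta:G(p^a)\to\GL_3(\Z/p^s\Z)$ is well defined, is a homomorphism, and satisfies
  \begin{equation}\label{eq:equivariance}
    \theta(\gamma g\gamma^{-1})=\Ad(\gamma')\theta(g)\Ad(\gamma')^{-1}\qquad\big((\gamma,\gamma')\in H^2\big).
  \end{equation}
  The image of~$\theta$ modulo~$p^2$ is a~$p$-group of bounded order. After increasing~$a$ by~$O(1)$, we may therefore assume that~$\theta\equiv1\bmod p^2$.

  The homomorphism~$\theta$ is far from trivial. To see this, split~$H$ according to the first coordinate modulo~$p^a$. One of the~$e^{o(k)}$ parts has a second projection of measure at least~$e^{-o(k)}$. The kernel of~$\Ad$ modulo~$p^b$ has measure~$O(p^{-3b})$. Taking a quotient of two elements of that part, we find~$g_0\in G(p^a)$ and~$b=o(k)$ with~$\theta(g_0)\not\equiv1\bmod p^b$.

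  Finally we linearize. If a matrix is congruent to~$1$ modulo~$p^2$, then raising it to the~$p$-th power increases the valuation of its difference from~$1$ by exactly one. Let~$t=\lfloor s/2\rfloor$. It follows that~$\theta\equiv1\bmod p^t$ on~$G(p^{a+t})$, and that~$\theta\equiv1\bmod p^{2t}$ on~$G(p^{a+2t})$. Hence~$g\mapsto p^{-t}(\theta(g)-1)$ induces an additive map
  \begin{equation*}
    \fg/p^t\fg\cong G(p^{a+t})/G(p^{a+2t})\longrightarrow\operatorname{End}(\fg/p^t\fg).
  \end{equation*}
  This is an element of~$V(\Z/p^t\Z)$, and by~\eqref{eq:equivariance} it is fixed by~$H^2$. Its value at~$g_0^{p^t}$ shows that it is non-zero modulo~$p^b$. Lift it to~$V(\Z)$ and divide by the largest possible power of~$p$. The resulting vector is fixed modulo~$p^{t-b}$, so we may take~$c=c_0/3$.
\end{proof}

\section{Ideal classes, sublattices and Hecke correspondences}\label{sec:classgroup}
We return to the situation of Theorem~\ref{thm:main}, with the following notation:
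\begin{itemize}
\item $\fo$ is the ring of integers of~$\Q(\sqrt D)$, where~$D<-4$;
\item $\fp$ and~$\fl$ are prime ideals above~$p$ and~$\ell$;
\item $\fs$ is an integral ideal of least norm~$\fN\le\sqrt{|D|}$ in the given class;
\item $S\subseteq\Cl(D)$ is the given invariant subset.
\end{itemize}
We need the following classical bound.
\begin{theorem}[{\cite[Prop.~3.4]{ELMV}}]\label{thm:venkov}
  Fix a non-degenerate integral ternary quadratic form~$Q$. Let~$a_1x^2+a_2xy+a_3y^2$ be a non-degenerate integral binary form, and let~$f^2$ be the largest square dividing all~$a_j$. The number of representations of the binary form by~$Q$, modulo~$\mathrm{SO}_Q(\Z)$, is~$\ll_{Q,\varepsilon}f\max_j|a_j|^\varepsilon$ for every~$\varepsilon>0$.
\end{theorem}
We apply it to~$Q=-\det$ on the integer matrices of trace zero, and to the forms~$Dx^2+txy+Dy^2$ with~$|t|\le D^2$. Here~$f\le2$, because~$D$ is fundamental.

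All losses are collected in one parameter. Choose~$\lambda=o(\log|D|)$ such that~$e^\lambda$ exceeds these representation numbers, the divisor function on~$[1,D^2]$, and each of~$\ell$,~$\log|D|$ and~$\sqrt{|D|}/|S|$.

\subsection{Reduced bases}
Fix the standard half-open fundamental domain for~$Y$. A fractional ideal~$\fa$ has a basis~$(\omega_1,\omega_2)$ for which~$\tau(\fa)=\omega_1/\omega_2$ lies in this domain. This \emph{reduced basis} is unique up to sign, and we use it to identify~$\fa$ with the row vectors~$\Z^2$.

Let~$\fm$ be an integral ideal of norm~$m$. Let~$\Lambda_\fm(\fa)\subseteq\Z^2$ be the sublattice corresponding to~$\fm\fa$. Let~$\gamma_\fm(\fa)$ be the matrix whose rows give the reduced basis of~$\fm\fa$. Once a sign is fixed, both depend only on the class of~$\fa$. We have~$\det\gamma_\fm(\fa)=m$ and
\begin{equation}\label{eq:cocycle}
  \Lambda_\fm(\fa)=\Z^2\gamma_\fm(\fa),\qquad\Lambda_{\fm\fn}(\fa)=\Lambda_\fn(\fm\fa)\gamma_\fm(\fa).
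\end{equation}
If~$\fm$ and~$\fn$ are coprime, then~$\Lambda_{\fm\fn}(\fa)=\Lambda_\fm(\fa)\cap\Lambda_\fn(\fa)$. If~$\fm$ is a power of~$\fp$ or of~$\fl$, then~$\Lambda_\fm(\fa)$ is cyclic.

Call a point~$\tau$ of the fundamental domain \emph{low} if~$\operatorname{Im}\tau\le e^{3\lambda}$, and call~$\fa$ low if~$\tau(\fa)$ is low. The reduced basis of a low ideal, rescaled to covolume one, forms a real matrix which has norm~$e^{O(\lambda)}$, as does its inverse.

\begin{lemma}\label{lem:low}
  All but~$e^{-2\lambda}\sqrt{|D|}$ classes are low. If~$\fa$ and~$\fm\fa$ are low, then the entries of~$\gamma_\fm(\fa)$ are at most~$e^{O(\lambda)}\sqrt m$ in absolute value. A lattice of index~$m$ in~$\Z^2$ has at most~$e^{O(\lambda)}$ bases of this size.
\end{lemma}
\begin{proof}
  We have~$\operatorname{Im}\tau(\fa)=\sqrt{|D|}/2\fN(\fa)$, and there are at most~$e^\lambda$ ideals of each norm up to~$D^2$. This gives the first claim. The second follows from the remark before the lemma.

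  For the third, let~$Z\ge1$. A lattice of covolume~$m$ has~$O(Z^2)$ primitive vectors of length at most~$Z\sqrt m$. If such a vector belongs to a basis of this size, then it has length at least~$\sqrt m/Z$, and so it can be completed in~$O(Z^2)$ ways.
\end{proof}

\subsection{Linnik's basic lemma}
\begin{lemma}\label{lem:linnik}
  Let~$\fm$ be a power of~$\fp$ or of~$\fl$, of norm~$m\le\sqrt{|D|}$. For all but~$e^{-2\lambda}\sqrt{|D|}$ low classes~$\fa$, there are at most~$e^{O(\lambda)}\sqrt{|D|}/m$ low classes~$\fb$ with~$\Lambda_\fm(\fb)=\Lambda_\fm(\fa)$.
\end{lemma}
The low classes that are not among the exceptions will be called \emph{$\fm$-regular}.
\begin{proof}
  It suffices to bound the number of such pairs~$(\fa,\fb)$ by~$e^{O(\lambda)}|D|/m$. Let~$M$ and~$M'$ be the matrices of multiplication by~$\sqrt D$ in the two reduced bases. They have trace zero, square~$D$, and entries of size at most~$e^{O(\lambda)}\sqrt{|D|}$. Each determines its class, and so does its negative.

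  Choose~$\rho\in\Z$ with~$\rho\equiv\sqrt D\bmod\fm$. Both matrices preserve the common sublattice and act by~$\rho$ on the cyclic quotient. In an adapted basis they are triangular modulo~$m$, with the same diagonal~$(-\rho,\rho)$. Therefore~$t=\operatorname{tr}(MM')\equiv2D\bmod m$, and~$t$ takes at most~$e^{O(\lambda)}|D|/m$ values.

  We have~$-\det(xM+yM')=Dx^2+txy+Dy^2$. The form~$-\det$ has signature~$(2,1)$ and~$D<0$. So this binary form is degenerate only if~$M'=\pm M$, that is, only if~$\fa=\fb$. There are at most~$e^{O(\lambda)}\sqrt{|D|}$ such pairs. For each other value of~$t$, Theorem~\ref{thm:venkov} gives at most~$e^\lambda$ orbits of pairs~$(M,M')$. The group~$\mathrm{PSL}_2(\Z)$ has finite index in~$\mathrm{SO}_Q(\Z)$, so each orbit contains~$O(1)$ pairs for which~$M$ comes from a reduced basis.
\end{proof}

\subsection{Classes close to a Hecke correspondence}
\begin{lemma}\label{lem:hecke}
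  Let~$\fm=\fl^N$ and~$m=\ell^N$. Let~$C\ne0$ be an integer matrix with entries at most~$B$ in absolute value. Assume that~$m^2\le\fN$ and~$2B^2<\fN$. Then the number of classes~$\fa$ such that~$\fa$ and~$\fs\fa$ are low and
  \begin{equation*}
    \Lambda_\fm(\fs\fa)\,C\subseteq\Lambda_\fm(\fa)
  \end{equation*}
  is at most~$e^{O(\lambda)}B^2\sqrt{|D|}/m$.
\end{lemma}
\begin{proof}
  The matrix~$C$ defines an additive map~$\phi:\fs\fa\to\fa$ with~$\phi(\fm\fs\fa)\subseteq\fm\fa$. Write~$\phi(y)=\alpha y+\beta\bar y$ with~$\alpha,\beta\in\Q(\sqrt D)$. Comparing determinants and norms, we get
  \begin{equation*}
    |\alpha|^2-|\beta|^2=\fN^{-1}\det C,\qquad|\alpha|+|\beta|\le e^{O(\lambda)}B\,\fN^{-1/2}.
  \end{equation*}
  If~$\beta=0$, then~$\alpha\fs$ is a non-zero integral ideal of norm~$\det C<\fN$, which is impossible. So~$\beta\ne0$.

  For~$\omega=(D+\sqrt D)/2\in\fo$ we have
  \begin{equation*}
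    \phi(\omega y)-\bar\omega\phi(y)=\sqrt D\,\alpha y,\qquad\omega\phi(y)-\phi(\omega y)=\sqrt D\,\beta\bar y.
  \end{equation*}
  Taking~$y\in\fs\fa$ shows that~$x=\sqrt D\alpha$ lies in~$\fs^{-1}$, and that the ideal~$\fb=\sqrt D\beta\,\bar\fs\bar\fa\fa^{-1}$ is integral. Taking~$y\in\fm\fs\fa$ shows that~$\fb\bar\fm\fm^{-1}$ is integral. Since~$\ell$ splits, it follows that~$\fm$ divides~$\fb$. With~$F(x)=\fN|x|^2$ we obtain
  \begin{equation}\label{eq:normequation}
    F(x)-N(\fb)=|D|\det C,\qquad m\mid N(\fb),\qquad F(x),N(\fb)\le Z^2|D|,
  \end{equation}
  where~$1\le Z\le e^{O(\lambda)}B$.

  Given~$x$, the norm~$N(\fb)\le D^2$ is determined, so there are at most~$e^\lambda$ choices for~$\fb$. The class of~$\fb$ is that of~$\fs^{-1}\fa^{-2}$. By genus theory this leaves at most~$e^\lambda$ classes~$\fa$. It remains to count the possible~$x$.

  The form~$F$ on~$\fs^{-1}$ is integral and primitive, with discriminant~$D$ and minimum~$\fN$. In a suitable basis it is
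  \begin{equation*}
    F(u,v)=\fN\Big(u+\frac{bv}{2\fN}\Big)^2+\frac{|D|}{4\fN}v^2.
  \end{equation*}
  Hence~$|v|\le2Z\sqrt\fN$, and for given~$v$ the variable~$u$ lies in an interval of length~$2Z\sqrt{|D|/\fN}$. Both ranges are longer than~$m$. So each residue class modulo~$m$ contains~$O(Z^2\sqrt{|D|}/m^2)$ of the pairs~$(u,v)$. Over~$\Z_\ell$ the form~$F$ is equivalent to~$uv$, so it takes any given value on at most~$(N+1)m\le e^\lambda m$ residue classes. By~\eqref{eq:normequation} the value of~$F(x)$ modulo~$m$ is prescribed, and the claim follows.
\end{proof}

\section{Entropy of shifted pairs}\label{sec:entropy}
Let~$\fa$ be uniformly distributed in~$S$, and put
\begin{equation*}
  \bL_\fm=\big(\Lambda_\fm(\fa),\Lambda_\fm(\fs\fa)\big),\qquad\bg_\fm=\big(\gamma_\fm(\fa),\gamma_\fm(\fs\fa)\big),\qquad\Xi_k=\bL_{\fp^k}.
\end{equation*}
The cyclic sublattices of index~$p^k$ in~$\Z^2$ are the points of~$\mathbf{P}^1(\Z/p^k\Z)$. So~$\Xi_k$ takes values in~$\Omega_k=\mathbf{P}^1(\Z/p^k\Z)^2$. This section is devoted to the following statement.
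\begin{proposition}\label{prop:entropy}
  Assume that~$\log\fN/\log|D|$ is bounded away from zero. Then there are integers~$k$ with~$\lambda=o(k)$ such that~$\Ent(\Xi_k)\ge\log|\Omega_k|-o(k)$.
\end{proposition}

We begin by choosing~$k$.
\begin{lemma}\label{lem:independence}
  There are integers~$k$ with~$\lambda=o(k)$ and~$k=o(\log|D|)$ such that~$\Inf(\Xi_k;\bg_{\fl^N})=o(k)$, uniformly for~$\ell^N\le p^k$.
\end{lemma}
\begin{proof}
  For any~$\fm$, the four classes~$\fa$,~$\fs\fa$,~$\fm\fa$,~$\fm\fs\fa$ are low with probability at least~$1-4e^{-\lambda}$. Every function of~$\fa$ has entropy~$O(\log|D|)$. Hence Lemma~\ref{lem:low} gives
  \begin{equation}\label{eq:basisentropy}
    \Ent(\bg_\fm\mid\bL_\fm)=O(\lambda).
  \end{equation}
  Write~$\bL=\bL_{\fl^N}$, and let~$k,t\ge0$. By~\eqref{eq:cocycle}, the pair~$(\bg_{\fp^t}(\fa),\bL(\fa))$ determines~$\bL(\fp^t\fa)$, and the pair~$(\bg_{\fp^t}(\fa),\Xi_k(\fp^t\fa))$ determines~$\Xi_{t+k}(\fa)$. Moreover~$\fp^t\fa$ has the same law as~$\fa$. Together with~\eqref{eq:basisentropy} this gives
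  \begin{equation*}
    \Ent(\Xi_{t+k}\mid\Xi_t,\bL)\le\Ent(\Xi_{t+k}\mid\bg_{\fp^t},\bL)+O(\lambda)\le\Ent(\Xi_k\mid\bL)+O(\lambda).
  \end{equation*}
  Summing over~$t=0,k,\dots,(J-1)k$, we get
  \begin{equation*}
    \Ent(\Xi_{Jk})-\Ent(\bL)\le J\,\Ent(\Xi_k\mid\bL)+O(J\lambda).
  \end{equation*}
  If~$\ell^N\le p^k$, then~$\Ent(\bL)=O(k)$. Using~\eqref{eq:basisentropy} once more, we conclude that
  \begin{equation}\label{eq:decrement}
    \frac{\Inf(\Xi_k;\bg_{\fl^N})}k\le\frac{\Ent(\Xi_k)}k-\frac{\Ent(\Xi_{Jk})}{Jk}+O\Big(\frac1J+\frac\lambda k\Big).
  \end{equation}
  Choose~$k_0$ and~$J\to\infty$ with~$\lambda=o(k_0)$ and~$J^Jk_0=o(\log|D|)$. As~$k$ runs through~$k_0,Jk_0,\dots,J^{J-1}k_0$, the differences on the right of~\eqref{eq:decrement} telescope to a bounded sum. One of them is therefore at most~$O(1/J)$.
\end{proof}

We keep this~$k$ for the rest of the section. For even~$N$ with~$\ell^N\le p^k$, put
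\begin{equation*}
  g_N=\ell^{-N/2}\bg_{\fl^N}\in\SL_2(\Z[1/\ell])^2.
\end{equation*}
Let~$\SL_2$ act on lines of row vectors by~$g\cdot\xi=\xi g^{-1}$. Then~\eqref{eq:cocycle} gives
\begin{equation}\label{eq:action}
  \Xi_k(\fl^N\fa)=g_N(\fa)\cdot\Xi_k(\fa).
\end{equation}
Consider the event that~$\fa$ and~$\fs\fa$ are~$\fl^N$-regular and that~$\fl^N\fa$ and~$\fl^N\fs\fa$ are low. It has probability~$1-o(1)$. Let~$\kappa_N$ be the law of~$g_N$ conditioned on this event. We use the same notation for its reductions modulo powers of~$p$.

\begin{lemma}\label{lem:spreading}
  Let~$\kappa'$ be either marginal of~$\kappa_N$, and let~$q$ be any power of~$p$. For every function~$f\ge0$ on~$\SL_2(\Z/q\Z)$ we have
  \begin{equation}\label{eq:spreading}
    \|\kappa'*f\|_2\le e^{O(\lambda)}\big(\|f\|_1+\ell^{-N/5}\|f\|_2\big).
  \end{equation}
  If~$N\log\ell\gg k$ and~$\kappa_N(A)\ge e^{-o(k)}$, then both projections of the group generated by~$A^{-1}A$ are Zariski dense in~$\SL_2$.
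\end{lemma}
\begin{proof}
  Let~$m=\ell^N$. By Lemmas~\ref{lem:low} and~\ref{lem:linnik}, the atoms of~$\kappa'$ have mass at most~$e^{O(\lambda)}/m$. They are of the form~$m^{-1/2}\gamma$ with~$\gamma$ primitive of determinant~$m$, and they have norm at most~$e^{O(\lambda)}$ in~$\SL_2(\R)$.

  Let~$B\subset\SL_2(\R)$ be a fixed ball. Let~$B'$ be a ball of matrices of norm at most~$e^{O(\lambda)}$ that contains all translates of~$B$ by these atoms. Given~$f'\ge0$, let~$F$ and~$F'$ be the functions on~$X_q$ obtained by summing~$1_B\otimes f$ and~$1_{B'}\otimes f'$ over~$\SL_2(\Z)$. Then~$\|F\|_1\ll\|f\|_1$,~$\|F\|_2\ll\|f\|_2$ and~$\|F'\|_2\le e^{O(\lambda)}\|f'\|_2$. Unfolding and positivity, followed by~\eqref{eq:hecke}, give
  \begin{equation*}
    \langle\kappa'*f,f'\rangle\le e^{O(\lambda)}\langle F,T_mF'\rangle\le e^{O(\lambda)}\big(\|f\|_1+m^{-1/5}\|f\|_2\big)\|f'\|_2.
  \end{equation*}
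  This proves~\eqref{eq:spreading}.

  Now let~$\Delta$ be the image modulo~$q$ of one projection of the group generated by~$A^{-1}A$, and let~$\delta$ be its measure. The corresponding projection of~$A$ lies in one left coset of~$\Delta$. Taking~$f=1_\Delta$ in~\eqref{eq:spreading}, we get~$\kappa_N(A)\le e^{O(\lambda)}(\delta^{1/2}+m^{-1/5})$. So~$\delta$ has a positive lower bound that does not depend on~$q$. The closure of the projection in~$\SL_2(\Z_p)$ is therefore open, and Zariski density follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
  Suppose that~$\Ent(\Xi_k)\le(2-2\varepsilon)k\log p$ along a subsequence, for some fixed~$\varepsilon\in(0,1)$. Let~$\nu$ be the law of~$\Xi_k$, and put
  \begin{equation*}
    E=\{x\in\Omega_k:\nu(x)\ge p^{-(2-\varepsilon)k}\}.
  \end{equation*}
  Then~$|E|\le p^{-\varepsilon k}|\Omega_k|$ and~$\nu(E)\ge\varepsilon/2$. Let~$\eta>0$ be a constant that is small in terms of~$\varepsilon$ and~$p$. Implied constants in the exponents~$O(\eta k)$ and~$O(\eta^2k)$ below do not depend on~$\eta$. Since~$\log\ell=o(k)$, there are even integers~$N$ and~$n$ with
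  \begin{equation*}
    \ell^N=p^{\eta k+o(k)},\qquad\ell^n=p^{\eta^2k+o(k)}.
  \end{equation*}
  Put~$\kappa=\kappa_n*\kappa_N*\kappa_n$. The middle factor will contradict Lemma~\ref{lem:hecke}, and the outer factors will bound the matrix~$C$ in that lemma.

  \emph{Step 1: the hypotheses of Proposition~\ref{prop:goursat}.} Let~$P_N$ be the joint law of~$(\Xi_k,g_N)$. By~\eqref{eq:action} and the invariance of~$S$, the variable~$g_N\cdot\Xi_k$ also has law~$\nu$. Hence
  \begin{equation*}
    \Inf(g_N\cdot\Xi_k;g_N)=\Inf(\Xi_k;g_N)=o(k).
  \end{equation*}
  Since~$\kappa_N$ arises by conditioning on an event of probability~$1-o(1)$, the value~$g$ of~$g_N$ satisfies~$\Prob(g_N=g)\le2\kappa_N(g)$ with probability~$1-o(1)$. Apply Lemma~\ref{lem:entropy}(2) to both pairs of variables and take the geometric mean. We find that
  \begin{equation}\label{eq:typical}
    P_N(x,g)\le e^{o(k)}\kappa_N(g)\sqrt{\nu(x)\nu(g\cdot x)}
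  \end{equation}
  outside a set of~$P_N$-measure~$o(1)$. The same holds with~$n$ in place of~$N$.

  Now run a Markov chain for three steps. Choose~$x_0$ with law~$\nu$. Given~$x_{j-1}$, choose~$h_j$ according to the conditional law under~$P_n$,~$P_N$,~$P_n$ for~$j=1,2,3$ respectively, and put~$x_j=h_j\cdot x_{j-1}$. Every~$x_j$ has law~$\nu$. So with probability at least~$\varepsilon/2-o(1)$, we have~$x_0\in E$ and all three steps satisfy~\eqref{eq:typical}. The square roots telescope, and each such trajectory has probability at most
  \begin{equation*}
    e^{o(k)}\kappa_n(h_1)\kappa_N(h_2)\kappa_n(h_3)\sqrt{\nu(x_0)\nu(x_3)}.
  \end{equation*}
  Let~$f=1_E\sqrt\nu$. Summing over these trajectories gives~$\langle\kappa*f,\sqrt\nu\rangle\ge e^{-o(k)}$ for the counting measure on~$\Omega_k$. Both~$f$ and~$\sqrt\nu$ have norm at most one, so~$\|\kappa*f\|_2\ge e^{-o(k)}\|f\|_2$. The group~$\SL_2(\Z/p^k\Z)^2$ acts transitively on~$\Omega_k$, and lifting~$f$ to the group gives hypothesis~(a).

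  Convolution with a probability measure does not increase~$L^2$-norms. So hypothesis~(b) follows by applying~\eqref{eq:spreading} a total of~$O(1/\eta)$ times. Let~$\Sigma$ and~$\Theta$ be as in Proposition~\ref{prop:goursat}.

  \emph{Step 2: an exact relation.} Let~$\mathcal T$ be the set of triples~$(h_1,h_2,h_3)$ in the support of~$\kappa_n\otimes\kappa_N\otimes\kappa_n$ whose product~$h_3h_2h_1$ reduces into~$\Sigma$. It has measure~$\delta\ge e^{-o(k)}$. For each coordinate, the triples whose section of~$\mathcal T$ in that coordinate has measure less than~$\delta/4$ have total measure at most~$\delta/4$. So we can fix~$(h_1,h_2,h_3)\in\mathcal T$ for which all three sections~$A_1,A_2,A_3$ have measure at least~$\delta/4$.

  Let~$\Pi\subset\SL_2(\Z[1/\ell])^2$ be the set of products of the triples in~$\mathcal T$. Consider the linear system
  \begin{equation*}
    gv=v\qquad(g\in\Pi^{-1}\Pi)
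  \end{equation*}
  for~$v\in V$. After clearing powers of~$\ell$, its coefficients are integers of size at most~$p^{O(\eta k)}$. The vector~$\Theta$ solves it modulo~$p^{\lfloor c\varepsilon k\rfloor}$ and is not divisible by~$p$. Hence every~$27\times27$ minor is divisible by~$p^{\lfloor c\varepsilon k\rfloor}$. These minors have size at most~$p^{O(\eta k)}$, so they vanish if~$\eta$ is small. Thus~$\Pi^{-1}\Pi$ fixes a non-zero vector of~$V(\Q)$.

  It follows that the group generated by~$\Pi^{-1}\Pi$ is not Zariski dense in~$\PGL_2\times\PGL_2$. It contains~$A_1^{-1}A_1$, so by Lemma~\ref{lem:spreading} both of its projections are Zariski dense. The group~$\PGL_2$ is simple and its algebraic automorphisms are inner. By Goursat's lemma, the Zariski closure is therefore the graph of conjugation by some~$C_0\in\GL_2(\C)$. Let pairs act on matrices by~$(\gamma,\gamma')\star C=\gamma'C\gamma^{-1}$. We have shown that
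  \begin{equation}\label{eq:constant}
    g\star C_0\text{ is independent of }g\in\Pi\text{, up to sign.}
  \end{equation}

  \emph{Step 3: bounding the height.} Put~$C_1=h_1\star C_0$ and~$C_2=h_2\star C_1$. Varying one coordinate of our triple at a time in~\eqref{eq:constant}, we get
  \begin{align*}
    g\star C_0&=\pm C_0\qquad(g\in A_1^{-1}A_1),\\
    g\star C_1&=\pm C_2\qquad(g\in A_2),\\
    g\star C_2&=\pm C_2\qquad(g\in A_3^{-1}A_3).
  \end{align*}
  With its signs fixed, the first line is a linear system for~$C_0$ whose coefficients can be taken to be integers of size at most~$p^{O(\eta^2k)}$. If~$C'$ is another solution, then~$C_0^{-1}C'$ commutes with the first projection of~$A_1^{-1}A_1$. By Lemma~\ref{lem:spreading} it is a scalar. So the solution space is a line, and by Cramer's rule~$C_0$ is proportional to an integer matrix with entries of size at most~$p^{O(\eta^2k)}$. The same then holds for~$C_1$, and by the third line it holds for~$C_2$.

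  Rescale~$C_0$ so that~$C_1$ is such an integer matrix. Then~$C_2$ is rational and~$\det C_2=\det C_1$. So the denominators of~$C_2$ divide the determinant of the small integer matrix proportional to it. After a further rescaling, both~$C_1$ and~$C_2$ are integral, and the entries of~$C_1$ are at most~$B=p^{O(\eta^2k)}$ in absolute value.

  \emph{Step 4: the contradiction.} Let~$\fm=\fl^N$. If~$g_N(\fa)\in A_2$, then~$\gamma_\fm(\fs\fa)C_1=\pm C_2\gamma_\fm(\fa)$, and hence~$\Lambda_\fm(\fs\fa)C_1\subseteq\Lambda_\fm(\fa)$. Since~$k=o(\log\fN)$, Lemma~\ref{lem:hecke} applies and gives
  \begin{equation*}
    e^{-o(k)}\le\kappa_N(A_2)\le e^{O(\lambda)}B^2\ell^{-N}=p^{-\eta k+O(\eta^2k)+o(k)}.
  \end{equation*}
  This is false if~$\eta$ is small.
\end{proof}

\section{Equidistribution of shifted Heegner points}\label{sec:final}
We now combine the entropy bounds with the discrepancy trick.
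\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let~$\varphi,\psi:Y\to[-1,1]$ be uniformly continuous, with~$\int\psi\,\mathrm dm_Y=0$. It suffices to show that
  \begin{equation}\label{eq:goal}
    \E\,\varphi\big(z(\fa)\big)\psi\big(z(\fs\fa)\big)\to0
  \end{equation}
  for all admissible sets~$S$. Indeed, the case~$\varphi=1$, applied to~$\fs^{-1}S$, shows that the points~$z(\fa)$ equidistribute. Together with~\eqref{eq:goal} this gives the theorem for products of two functions in~$C_c(Y)$, and hence in general.

  Passing to subsequences, we may assume that either~$\log\fN/\log|D|$ is bounded away from zero or~$\log\fN=o(\log|D|)$. Fix~$\eta\in(0,1)$, and let~$\vartheta$ be as in Proposition~\ref{prop:discrepancy}. By~\eqref{eq:hecke} we can fix~$L$ such that, for every~$q$ and all~$j\ge L$, the operator~$U^j$ has norm at most~$\vartheta/2$ on functions of mean zero. In each case we set up a random model, consisting of an initial datum~$\iota$ and an independent path~$x$ that is uniform in a finite set~$\Omega$.

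  \emph{Large shifts.} Let~$k$ be as in Proposition~\ref{prop:entropy}. Take two independent walks~$(z'_t)$ and~$(z_t)$ on~$Y$. Up to time~$k$ they are determined by a pair~$\iota$ of points of the fundamental domain and an element~$x$ of~$\Omega=\Omega_k$. Put
  \begin{equation*}
    \Phi_t=\varphi(z'_t)\psi(z_t)\qquad\big(t\in I=(L,k]\big).
  \end{equation*}
  Treat the first walk as auxiliary randomness. Then Proposition~\ref{prop:discrepancy} applies with~$u=|U^L\psi|$. To a class~$\fa$ we attach~$\iota(\fa)=(\tau(\fa),\tau(\fs\fa))$ and~$x(\fa)=\Xi_k(\fa)$. For these data,~$\Phi_t$ equals~$\varphi(z(\fp^t\fa))\psi(z(\fs\fp^t\fa))$.

  \emph{Small shifts.} Enlarge~$\lambda$ so that~$\fN\le e^\lambda$, and let~$k$ be the largest integer with~$p^k\le\sqrt{|D|}$. By minimality,~$\fs$ is not divisible by any rational prime. After possibly replacing~$\fp$ by~$\bar\fp$, we can write~$\fs=\fq\fp^r$, where~$\fo/\fq$ is cyclic of order~$q$ coprime to~$p$. Note that~$r=O(\lambda)=o(k)$.

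  Take the walk~$(z_t)$ on~$Y_0(q)$. Here~$\iota$ consists of a point of the fundamental domain and a cyclic sublattice of~$\Z^2$ of index~$q$, and~$\Omega=\mathbf{P}^1(\Z/p^k\Z)$. Put
  \begin{equation*}
    \Phi_t=\varphi(\pi_1z_{t-r})\psi(\pi_2z_t)\qquad\big(t\in I=(r+2L,k]\big).
  \end{equation*}
  If~$r\ge L$, then Proposition~\ref{prop:discrepancy} applies with~$u=|U^L(\psi\circ\pi_2)|$. If~$r<L$, write~$\E(\Phi_t\mid\Fcal_{t-r})=\Psi(w_{t-r})$. We have~$|\Psi|\le1$ and, by~\eqref{eq:hecke},
  \begin{equation*}
    \int\Psi=\langle\varphi,T_\fN\psi\rangle=o(1).
  \end{equation*}
  So the proposition applies with~$2L$ in place of~$L$ and~$u=|U^{2L-r}\Psi|$. To a class~$\fa$ we attach~$\iota(\fa)=(\tau(\fa),\Lambda_\fq(\fa))$ and~$x(\fa)=\Lambda_{\fp^k}(\fa)$. For these data,~$\Phi_t$ equals~$\varphi(z(\fp^{t-r}\fa))\psi(z(\fs\fp^{t-r}\fa))$.

  \emph{Conclusion.} In both cases~$\lambda=o(k)$ and
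  \begin{equation}\label{eq:maximal}
    \Ent\big(x(\fa)\big)\ge\log|\Omega|-o(k).
  \end{equation}
  For large shifts this is Proposition~\ref{prop:entropy}. For small shifts it follows from Lemma~\ref{lem:linnik}, by conditioning on~$\fa$ being~$\fp^k$-regular. Define the discrepancy
  \begin{equation*}
    \mathcal D(\iota,x)=\frac1{|I|}\sum_{t\in I}\Phi_t.
  \end{equation*}
  Since~$S$ is invariant under~$\fp$, the left side of~\eqref{eq:goal} equals~$\E\,\mathcal D(\iota(\fa),x(\fa))$.

  Let~$B\subseteq\Omega$ be the set of~$x$ such that~$|\mathcal D(\iota,x)|>6\eta$ for some~$\iota$ whose points in the fundamental domain are low. Moving these points by a hyperbolic distance at most~$\rho$ moves every point of the walks by at most~$\rho$. Hence, by uniform continuity, for each~$x\in B$ we have~$|\mathcal D(\iota,x)|>5\eta$ on a set of initial data of probability at least~$e^{-O(\lambda)}$. As~$|I|\sim k$, Proposition~\ref{prop:discrepancy} gives
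  \begin{equation*}
    |B|\ll e^{O(\lambda)-ck}|\Omega|
  \end{equation*}
  with a fixed~$c>0$. By~\eqref{eq:maximal} and Lemma~\ref{lem:entropy}(1), we have~$x(\fa)\notin B$ with probability~$1-o(1)$. The classes~$\fa$ and~$\fs\fa$ are also low with probability~$1-o(1)$. Therefore the left side of~\eqref{eq:goal} has absolute value at most~$6\eta+o(1)$. Since~$\eta$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
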